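\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,dsfont}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\lam{\lambda}
\newcommand\Lam{\Lambda}
\newcommand\Om{\Omega}
\newcommand\om{\omega}
\newcommand\1{\mathds{1}}
\newcommand\eps{\varepsilon}
\newcommand\cW{\mathcal{W}}
\newcommand\cP{\mathcal{P}}
\newcommand\cL{\mathcal{L}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dig}{\operatorname{dig}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Spectrality of polytopes is undecidable in dimension three}
\author{Claude}
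\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether a polytope in $\R^3$ with rational vertices, not necessarily convex or connected, has an orthogonal basis of exponentials. The problem remains undecidable for polytopes that tile periodically, and also for polytopes that weakly tile their complement but do not tile. Thus no effectively checkable condition can take the place of tiling in Fuglede's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^d$ be a bounded set of positive measure. If the functions $e^{2\pi i\lam\cdot x}$, $\lam\in\Lam$, form an orthogonal basis of $L^2(\Om)$, then $\Om$ is said to be \emph{spectral}, with \emph{spectrum} $\Lam$. Fuglede's conjecture \cite{Fug74} proposed a geometric description of these sets: they should be the ones that tile $\R^d$ by translations. The description is correct for convex bodies \cite{LM22}. For general sets, both implications fail when $d\ge3$ \cite{Tao04}, \cite{KM06a}, \cite{KM06b}, \cite{FMM06}, and planar counterexamples are given in the recent preprint \cite{Zha26}.

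One implication survives in a relaxed form, found by Lev and Matolcsi.

\begin{definition}
A \emph{weak tiling measure} for $\Om$ is a positive, locally finite measure $\nu$ with $\1_\Om\ast(\delta_0+\nu)=1$ a.e. If there is one, $\Om$ is said to \emph{weakly tile its complement}.
\end{definition}

All spectral sets have this property \cite[Theorem 1.5]{LM22}. Kolountzakis, Lev and Matolcsi \cite{KLM23}, \cite{KLM25} showed that it strongly restricts the geometry of polytopes and of finite unions of intervals. It is not a sufficient condition, however. There are even weak tiles which are neither spectral nor tiles \cite{KLMS}, \cite{FK26}.

This leaves open the problem behind the conjecture, which is to tell from the shape of a set whether it is spectral. We show that this problem has no effective solution, already for polytopes in $\R^3$. Being told whether the polytope tiles does not help.

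The results are stated in Section~\ref{sec2}. In Section~\ref{sec3} we use weak tiling to build polytopes whose spectra obey prescribed discrete constraints. Section~\ref{sec4} describes an undecidable puzzle, and Section~\ref{sec5}, the main part of the proof, expresses the puzzle by such constraints. The proof is completed in Section~\ref{sec6}, and Section~\ref{sec7} lists some questions.

\section{Spectral polytopes}
\label{sec2}

\subsection{}
By a \emph{rational polytope} in $\R^d$ we mean the interior of a finite union of $d$-dimensional simplices with rational vertices. It need not be convex or connected.

Spectrality is decidable for two large classes of rational polytopes. A convex polytope is spectral if and only if it tiles \cite{LM22}, and this can be read off from its faces \cite{Ven54}, \cite{McM80}. A union of cubes $A+(0,1)^d$, with $A\subset\Z^d$ finite, is spectral if and only if $A$ is spectral in $\Z^d$ \cite{KM06a}. The latter condition is a finite system of real polynomial equations, so Tarski's decision procedure applies.

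For tilings, Greenfeld and Tao disproved the periodic tiling conjecture \cite{GT24}. They also proved that tiling by one finite subset of $\Z^d$ is undecidable when $d$ is part of the input \cite{GT23}. A tile of $\Z^3$ with no periodic tiling is constructed in \cite{Ope26}. These results concern unions of lattice cubes, for which spectrality is decidable, so they do not carry over to spectral sets. We are not aware of an earlier undecidability result for spectrality in any dimension.

A \emph{Wang system} is a finite set $\cW$ of tiles, together with lists of the pairs allowed as horizontal and as vertical neighbors. It \emph{tiles the plane} if some map $\Z^2\to\cW$ uses only allowed pairs. Berger \cite{Ber66} effectively assigned to each Turing machine a Wang system which tiles the plane if and only if the machine never halts. Our main result is the following.

\begin{thm}
\label{main}
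There is an algorithm which, given a Wang system $\cW$, produces rational polytopes $\Om,\Om'\subset\R^3$ and a finite set $T\subset\mathbb Q^3$ such that:
\begin{enumerate}
\item[(i)] $\Om$ tiles $\R^3$ by translations along $T+\Z^3$;
\item[(ii)] $\Om'$ weakly tiles its complement, but does not tile;
\item[(iii)] if $\cW$ tiles the plane then $\Om$ and $\Om'$ are both spectral, and otherwise neither of them is spectral;
\item[(iv)] no spectrum of $\Om$ is invariant under a lattice of rank three.
\end{enumerate}
\end{thm}

Together with Berger's theorem, this gives at once:

\begin{thm}
No algorithm decides whether a rational polytope in $\R^3$ is spectral. This remains true if the polytope is given together with a periodic tiling, and also if it is known to be a weak tile which does not tile. In each of these classes, the spectral polytopes are not recursively enumerable.
\end{thm}

So spectrality is not equivalent to the existence of any finite, effectively checkable object. If we take a machine that searches for a contradiction in ZFC, we obtain a tile of $\R^3$ which is spectral if and only if ZFC is consistent. By (iv), there is also a rational polytope which tiles periodically and is spectral, but has no periodic spectrum.

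\subsection{}
Several ideas in the proof come from earlier work. Stacking different sets in order to force a common spectrum goes back to \cite{KM06a}. Cutting cavities is a familiar way to make tilings rigid, and we apply it to the weak tiling measure of \cite{LM22}. The puzzle in Section~\ref{sec4} is a variant of the two-prime Sudoku of Greenfeld and Tao \cite{GT23}, which has a precursor in \cite{AL74}. We prove the version that we need in full. For aperiodic tiles, dimension three was reached in \cite{Ope26}. We do not use that result, but we claim no priority for the idea of storing a puzzle in a cyclic group through dependencies between coordinates of coprime orders.

The new step is to impose the rules of the puzzle by orthogonality of exponentials, using sets which have a common tiling whether or not the puzzle is solvable.

We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$ and $\Z_m=\Z/m\Z$, and denote Lebesgue measure by $|\Om|$. Characters are regarded as homomorphisms into $\T$. For a subset $E$ of the dual of a discrete group, $\ft\1_E(\gamma)=\int_Ee(-\chi(\gamma))\,d\chi$, where $d\chi$ is the Haar probability measure.

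\section{Weak tiling and spectra contained in a lattice}
\label{sec3}

\subsection{The weak tiling measure of a spectrum}
\label{secmu}
Let $\Lam$ be a spectrum of a bounded open set $\Om\subset\R^3$, and let $\delta_\Lam=\sum_{\lam\in\Lam}\delta_\lam$. We use three standard facts, see \cite[Section 3]{GL16} and \cite[Section 3]{LM22}. First, $\Lam$ is uniformly discrete and has uniform density $|\Om|$. Second, every sequence of translates of $\Lam$ has a subsequence converging locally to a spectrum of $\Om$. Third,
\begin{equation}
\label{gap}
\ft\delta_\Lam=|\Om|\,\delta_0\quad\text{in the open set }\Om-\Om.
\end{equation}

We recall how a weak tiling is obtained from $\Lam$. Put $\Lam_R=\Lam\cap[-R,R]^3$ and
\[
d\mu_R=\frac1{|\Om|\,\#\Lam_R}\Big|\sum_{\lam\in\Lam_R}e(\lam\cdot x)\Big|^2dx.
\]
Orthogonality gives $\1_\Om\ast\mu_R=1$. Hence, along some sequence $R\to\infty$, the measures $\mu_R$ converge vaguely to a positive measure $\mu$ with $\1_\Om\ast\mu=1$ a.e. If $\varphi$ is an even Schwartz function and $\ft\varphi$ has compact support, then
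\begin{equation}
\label{auto}
\int\ft\varphi(x+t)\,d\mu(x)=\lim_R\frac1{|\Om|\,\#\Lam_R}\sum_{\lam\in\Lam_R}\sum_{\lam'\in\Lam}\varphi(\lam'-\lam)\cos\big(2\pi t\cdot(\lam'-\lam)\big),
\end{equation}
since the terms with $\lam'\notin\Lam_R$ are negligible. If $t=0$ and $\supp\ft\varphi\subset\Om-\Om$, the right hand side equals $\ft\varphi(0)$ by \eqref{gap}. Shrinking the support of $\ft\varphi$ gives $\mu(\{0\})=1$. So $\mu-\delta_0$ is a weak tiling measure for $\Om$.

\subsection{Orthogonal sets of full density}
A set is \emph{orthogonal} for $W$ if $\ft\1_W$ vanishes on its nonzero differences. Let $Q_n=\Z^3\cap[-n,n]^3$.

\begin{thm}
\label{dens}
Let $W\subset\R^3$ be a bounded open set whose $\Z^3$-translates are pairwise disjoint. Suppose there are orthogonal sets $\Lam_n\subset Q_n$ with $\#\Lam_n\ge(|W|-o(1))\,\#Q_n$. Then $W$ has a spectrum contained in $\Z^3$.
\end{thm}

\begin{proof}
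By Bessel's inequality, $D_n(k)=|W|^2-\sum_{\lam\in\Lam_n}|\ft\1_W(k-\lam)|^2$ is nonnegative. Since $\sum_{k\in\Z^3}|\ft\1_W(k)|^2=|W|$, we have $\sum_{k\in Q_n}D_n(k)=o(n^3)$. Hence there are $k_n\in\Z^3$ such that $D_n(k_n+k)\to0$ for every $k\in\Z^3$. A subsequence of the sets $\Lam_n-k_n$ converges pointwise to an orthogonal set $\Lam\subset\Z^3$. By dominated convergence, $\sum_{\lam\in\Lam}|\ft\1_W(k-\lam)|^2=|W|^2$ for all $k\in\Z^3$. So each function $e(k\cdot x)$ lies in the closed span of the exponentials with frequencies in $\Lam$. These functions are complete in $L^2(W)$, and therefore $\Lam$ is a spectrum.
\end{proof}

\subsection{Cavities}
Let $\cL$ be $\Z^3$ or $8\Z^3$, and let $\cL^*$ be its dual lattice.

\begin{thm}
\label{cav}
Let $W$ be a rational polytope whose $\cL$-translates are pairwise disjoint, and let $t_1,\dots,t_J$ be distinct nonzero vectors generating $\cL$. By translating finitely many pieces of $W$ along $\cL$, one can effectively construct a rational polytope $\Om$ such that:
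\begin{enumerate}
\item[(i)] every weak tiling measure for $\Om$ has mass one at each point $-t_j$;
\item[(ii)] every tiling by translates of $\Om$ is $\cL$-periodic;
\item[(iii)] if $\Lam$ is a spectrum of $\Om$, then some limit of translates of $\Lam$ is a spectrum contained in $\cL^*$.
\end{enumerate}
\end{thm}

Since $W$ and $\Om$ coincide modulo $\cL$, up to measure zero, they have the same spectra in $\cL^*$. They also have the same $\cL$-periodic tilings and weak tilings.

\begin{proof}
Choose small open axis-parallel boxes $H_1,\dots,H_J$ with rational vertices, whose closures are disjoint and lie in a ball inside $W$. We take them of equal volume, with no two being translates of each other. Let
\[
\Om=\Big(W\setminus\bigcup_j\overline{H_j}\Big)\cup\bigcup_j(H_j+t_j).
\]
The boxes $H_j+t_j$ are connected components of $\Om$. If the boxes are small enough, each of the finitely many other components has larger diameter than all the boxes.

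Let $\nu$ be a weak tiling measure. Then $\int|\Om\cap(\Om+t)|\,d\nu(t)=0$, so for $t\in\supp\nu$ the open set $\Om+t$ misses $\overline\Om$. In particular it misses $\partial H_j$. A component of $\Om+t$ which meets $H_j$ is therefore contained in $H_j$, and by the choice of the boxes this forces $t=-t_j$. As $\1_\Om\ast\nu=1$ a.e.\ on $H_j$, we get (i).

If $\Om$ tiles along a set $U$, then (i) gives $U-t_j\subset U$. Both sets are tiling sets, so they are equal. This proves (ii).

For (iii), choose an even Schwartz function $\varphi>0$ with $\ft\varphi\ge0$ and $\supp\ft\varphi\subset\Om-\Om$. For instance, take $\ft\varphi=(\psi\ast\psi)^2$, where $\psi\ge0$ is an even bump function with small support. Let $\mu$ be as in Section~\ref{secmu}. By (i),
\[
\int\ft\varphi(x+t_j)\,d\mu(x)\ge\ft\varphi(0)=\int\ft\varphi\,d\mu.
\]
Hence, by \eqref{auto}, the average over $\lam\in\Lam_R$ of the nonnegative quantity
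\[
\sum_{\lam'\in\Lam}\varphi(\lam'-\lam)\sum_j\Big(1-\cos\big(2\pi t_j\cdot(\lam'-\lam)\big)\Big)
\]
tends to zero. Choose points $\lam_n\in\Lam$ along which this quantity tends to zero, and pass to a limit of the sets $\Lam-\lam_n$. Since $\varphi>0$, every point $\xi$ of the limit satisfies $t_j\cdot\xi\in\Z$ for all $j$, so it lies in $\cL^*$.
\end{proof}

\subsection{Stacking}
\label{secstack}
Let $\Gamma=\Z^2\times\Z_M$, viewed as a quotient of $\Z^3$. Its dual is the subgroup $G=\T^2\times(M^{-1}\Z/\Z)$ of $\T^3$. Fix a subgroup $O\subset\Z_M$ of order $L$. Its annihilator $O^\perp$ is an open subgroup of $G$ of index $L$.

\begin{definition}
A \emph{test} is a set $E\subset G$ of Haar measure $1/L$, each of whose $M$ slices is a finite union of rational polygons, up to boundaries. A \emph{transversal} is a subset of $\Gamma$ with exactly one point in each coset of $O$. It \emph{passes} the test $E$ if $\ft\1_E$ vanishes on its nonzero differences.
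\end{definition}

Every transversal passes the cosets of $O^\perp$, as their Fourier transforms are supported on $O$.

\begin{thm}
\label{stack}
Given finitely many tests, one can effectively construct a rational polytope $W\subset(0,1)^3$ of volume $1/L$ such that:
\begin{enumerate}
\item[(i)] if some transversal passes all the tests, then $W$ has a spectrum in $\Z^3$;
\item[(ii)] every spectrum of $W$ in $\Z^3$ is the preimage of such a transversal;
\item[(iii)] if $O^\perp$ and all the tests tile $G$ along the same set $T$, then $W$ tiles $\R^3$ along $T+\Z^3$.
\end{enumerate}
\end{thm}

\begin{proof}
List the tests and all the cosets of $O^\perp$ as $E_1,\dots,E_J$. Choose disjoint closed rational intervals $I_1,\dots,I_J\subset(\frac12,1)$, ordered from left to right, with strictly increasing lengths. For $0\le s<1$, put $E(s)=E_j$ if $s\in I_j$, and $E(s)=O^\perp$ if $s$ lies in none of the intervals. Let $W\subset(0,1)^3$ be the polytope representing the set
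\[
W_0=\{\chi+(0,0,s/M):0\le s<1,\ \chi\in E(s)\}\subset\T^3.
\]
Then $|W|=1/L$, and (iii) is clear. If $k\in\Z^3$ has image $\gamma$ in $\Gamma$, then
\begin{equation}
\label{layers}
\ft\1_W(k)=\int_0^1\ft\1_{E(s)}(\gamma)\,e(-k_3s/M)\,ds.
\end{equation}

Suppose a transversal passes all the tests, and let $k\ne0$ be a difference of two points of its preimage. If $\gamma\ne0$, the integrand in \eqref{layers} vanishes. If $\gamma=0$, then $k_3$ is a nonzero multiple of $M$ and the integral vanishes. So the preimage is orthogonal. It has density $1/L$, and Theorem~\ref{dens} gives (i).

To prove (ii), we first show that every $t\in\T^3\setminus G$ is a difference of two interior points of $W_0$. Replacing $t$ by $-t$ if needed, write $t=\chi+(0,0,s/M)$ with $\chi\in G$ and $0<s\le\frac12$. Choose $j$ with $E_j=\chi+O^\perp$. The interval $I_j-s$ is not contained in any $I_i$. For $i\ge j$ this is due to its position, and for $i<j$ to its length. So it has an interior point $s'$ outside all the $I_i$. The points $(0,0,s'/M)$ and $t+(0,0,s'/M)$ are then interior to $W_0$.

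Let $\Lam\subset\Z^3$ be a spectrum of $W$. By \eqref{gap} and the previous paragraph, $\ft\delta_\Lam$ is supported on $G$, as a distribution on $\T^3$. For fixed $k_1,k_2$, the sequence $k_3\mapsto\1_\Lam(k)$ thus has Fourier transform supported on $M^{-1}\Z/\Z$. Being bounded, it is $M$-periodic. So $\Lam$ is the preimage of a set $\Lam_0\subset\Gamma$.

If $\gamma\ne0$ is a difference of $\Lam_0$, then \eqref{layers} vanishes for all $k_3$ in a residue class modulo $M$. Hence $\ft\1_{E(s)}(\gamma)=0$ for a.e.\ $s$, and so $\ft\1_{E_j}(\gamma)=0$ for all $j$. In particular $\gamma\notin O$. Finally, $\Lam_0$ meets every coset $\gamma_0+O$. Otherwise the function equal to $e(\chi(\gamma_0))$ on the part $s<\frac12$ of $W_0$, and to zero elsewhere, would be orthogonal to all the exponentials with frequencies in $\Lam$.
\end{proof}

\section{A puzzle on lines}
\label{sec4}

\subsection{}
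We may assume that $\cW$ tiles a $2\times2$ square. If it does not, we replace it by a fixed system which tiles this square but not the plane. A \emph{corner} is a triple of tiles $t_{00},t_{10},t_{01}$ such that $t_{10}$ is allowed to the right of $t_{00}$, and $t_{01}$ is allowed above $t_{00}$.

Put $r_1=17$, $r_2=37$ and $N=(r_1r_2)^2$. For a prime $r$ and an integer $m=r^km'$ with $r\nmid m'$, write $\ord_rm=k$ and $\dig_rm=m'\bmod r$.

A \emph{letter} is a tuple $(z^1,a^1,z^2,a^2,\theta)$ with $z^i,a^i\in\Z_{r_i}$ and $\theta\in\cW$. A \emph{word} is a sequence of letters indexed by $0\le n<N$. It is \emph{legal} if there are a corner $(t_{\alpha\beta})$ and affine functions $u_1,u_2:\Z\to\Z$, with $u_i$ not identically zero modulo $r_i$, such that:
\begin{enumerate}
\item[(L1)] $z^i_n$ is an affine function of $n$ modulo $r_i$, and $a^i_n=z^i_n$ whenever $z^i_n\ne0$;
\item[(L2)] $a^i_n=\dig_{r_i}u_i(n)$ whenever $r_i^2\nmid u_i(n)$;
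\item[(L3)] $\theta_n=t_{\alpha\beta}$ whenever $(\alpha,\beta)=(\ord_{r_1}u_1(n),\ord_{r_2}u_2(n))$ is one of $(0,0)$, $(1,0)$, $(0,1)$.
\end{enumerate}
Only $u_i$ modulo $r_i^2$ matters, so the legal words can be listed. The slopes of the two affine functions in (L1) are called the \emph{slopes} of the word.

For $x\in\Z^2$ put $\ell_n(x)=x_2+nx_1$. A \emph{solution} is a family of maps $\sigma_0,\dots,\sigma_{N-1}$ from $\Z$ to letters such that the word
\[
w(x)=\big(\sigma_n(\ell_n(x))\big)_{0\le n<N}
\]
is legal for every $x\in\Z^2$. Thus a letter is written on each line $\{\ell_n=m\}$, and the $N$ lines through any point must spell a legal word. The solution is \emph{nondegenerate} if neither slope of $w(x)$ is constant in $x$. We denote the components of $\sigma_n(m)$ by $z^i_n(m)$, $a^i_n(m)$, $\theta_n(m)$.

\begin{thm}
\label{puzzle}
\leavevmode
\begin{enumerate}
\item[(i)] Every element of $\Z_{r_1}\times\Z_{r_2}$ is the pair of slopes of some legal word.
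\item[(ii)] If $\cW$ tiles the plane, there is a solution in which the slopes of $w(x)$ are $x_1\bmod r_1$ and $x_1\bmod r_2$.
\item[(iii)] If there is a nondegenerate solution, then $\cW$ tiles the plane. In such a solution, $\sigma_0$ is not periodic.
\end{enumerate}
\end{thm}

\subsection{Rigidity of the digits}
Let $r$ be $r_1$ or $r_2$. We will use the following remark several times: if two affine functions on $\Z_r$, neither identically zero, agree wherever both are nonzero, then they are equal.

\begin{thm}
\label{digits}
Let $a_n:\Z\to\Z_r$, $0\le n<N$. Suppose that for every $x\in\Z^2$ the sequence $a_n(\ell_n(x))$ satisfies \textup{(L2)}, with some affine $u$ not identically zero modulo $r$. Suppose also that $a_n(m)=m$ whenever $r\nmid m$. Then there is $\zeta\in\Z^2$ such that $a_n(rm)=m+\ell_n(\zeta)$ whenever the right hand side is nonzero in $\Z_r$.
\end{thm}

\begin{proof}
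Fix $0\le n_0<r$ and put $b(j,k)=a_{n_0+rj}(rk)$ for $0\le j\le r$. Let $z\in\{1,2\}$, $i\in\Z$ and $x=(z,ri-n_0z)$, so that $\ell_{n_0+rj}(x)=r(i+zj)$. By the remark, the function $u$ belonging to $x$ satisfies $u(n)\equiv\ell_n(x)\pmod r$. Hence $u(n_0+rj)/r$ is an integer affine function of $j$, with slope $z$ modulo $r$. So each line $k=i+zj$ has a constant $\beta\in\Z_r$ such that, on this line,
\[
b(j,k)=k+\beta\quad\text{whenever }k+\beta\ne0.
\]

Let $\beta,\beta'$ be the constants of the lines $k=i+j$ and $k=i+1+j$. Choose $0\le j<r$ so that, with $k=i+j$, none of $k+\beta$, $k+\beta'$, $k+2+\beta$, $k+2+\beta'$ is zero. The points $(j,k)$ and $(j+1,k+2)$ lie on the first and second line respectively. They also lie on a line of slope $2$, with some constant $\beta''$. At least one of $k+\beta''$, $k+2+\beta''$ is nonzero, so $\beta''\in\{\beta,\beta'\}$. But then both are nonzero, and $\beta=\beta''=\beta'$. Thus all lines of slope $1$ have the same constant. Letting $n_0$ vary, we obtain a function $\beta:\Z_r\to\Z_r$ with $a_n(rk)=k+\beta(n)$ whenever the right hand side is nonzero.

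It remains to show that $\beta$ is affine. By (L2) at the points of $r\Z^2$, for each affine $A$ there is an affine $u\not\equiv0$ on $\Z_r$ which agrees with $\beta+A$ wherever both are nonzero. First choose a constant $A$ such that $\beta+A$ has at most one zero. This shows that $\beta$ is the sum of an affine function and a function $\eps$ supported on at most two points. Next choose $A$ so that $\beta+A=c+\eps$, with $c$ constant, and so that this function has no zeros. The corresponding $u$ equals $c$ at $r-3$ or more points. Hence $u\equiv c\ne0$, and therefore $\eps=0$.
\end{proof}

\subsection{}
We now prove the main result of this section.

\begin{proof}[Proof of Theorem~\ref{puzzle}]
(i) Choose an integer $A\ge0$ with the prescribed residues, and put $u_i(n)=An+1$, $z^i_n=u_i(n)\bmod r_i$ and $a^i_n=\dig_{r_i}u_i(n)$. Take any corner, and choose the $\theta_n$ in accordance with (L3).

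(ii) Let $\Theta:\Z^2\to\cW$ be a tiling. For $m\ne0$ put
\[
z^i_n(m)=m\bmod r_i,\quad a^i_n(m)=\dig_{r_i}m,\quad\theta_n(m)=\Theta(\ord_{r_1}m,\ord_{r_2}m),
\]
and put $\sigma_n(0)=(0,1,0,1,\Theta(0,0))$. For $x\ne0$, let $r_i^{k_i}$ be the largest power of $r_i$ dividing $x$. Then $w(x)$ is legal, with $u_i(n)=\ell_n(x)/r_i^{k_i}$ and $t_{\alpha\beta}=\Theta(k_1+\alpha,k_2+\beta)$. For $x=0$ take $u_i=1$ and $t_{\alpha\beta}=\Theta(\alpha,\beta)$.

(iii) Fix $r=r_i$ and drop the index $i$. By (L1), for $0<n<N-1$ and all $j,k\in\Z$,
\[
z_{n+1}(2j-k)=2z_n(j)-z_{n-1}(k).
\]
Comparing with $(j+1,k+2)$ shows that $z_n(j+1)-z_n(j)$ does not depend on $j$. So $z_1,z_2$ are affine, and the identity with $n=1$ shows that they have the same slope $c$. These two maps determine the others by (L1). Hence $z_n(m)=cm+\ell_n(d)$ for all $n$, with a fixed $d\in\Z^2$. The slope of $w(x)$ is $cx_1+d_1$, so $c\ne0$ by nondegeneracy.

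We claim that for each $k\ge1$ there is $\xi\in\Z^2$ with
\begin{equation}
\label{adic}
a_n(\ell_n(\xi)+m)=c\,\dig_rm\quad\text{whenever }r^k\nmid m.
\end{equation}
This condition depends only on $\xi$ modulo $r^k$. For $k=1$ it follows from (L1). If it holds for $k$, apply Theorem~\ref{digits} to the maps $m\mapsto c^{-1}a_n(\ell_n(\xi)+r^{k-1}m)$. Then \eqref{adic} holds for $k+1$, with $\xi-r^k\zeta$ in place of $\xi$.

Fix $k$. By the Chinese remainder theorem, one $\xi$ serves both primes, and after translating the solution we may take $\xi=0$. Let $0\le i,j<k$ and $D=r_1^ir_2^j$. Suppose $x$ is nonzero modulo each of $r_1,r_2$. By \eqref{adic} and the remark, the functions $u_1,u_2$ for the word $w(Dx)$ are nonzero multiples of $n\mapsto\ell_n(x)$, modulo $r_1,r_2$ respectively. So by (L3), the tile $\theta_n(D\ell_n(x))$ is the same for all $n$ such that $\ell_n(x)$ is coprime to $r_1r_2$. The values $\ell_n(x)$ and $\ell_{n+1}(x)$ can be prescribed arbitrarily. It follows that there is a tile $\Theta(i,j)$ with
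\[
\theta_n(Dm)=\Theta(i,j)\quad\text{for all $n$ and all $m$ coprime to }r_1r_2.
\]

Now take $x=(1,0)$, so that $\ell_n(x)=n$, and let $(t_{\alpha\beta})$ be a corner for $w(Dx)$. Taking $n=1$ gives $t_{00}=\Theta(i,j)$. For at least one $n\in\{r_1,2r_1\}$ we have $\ord_{r_1}u_1(n)=1$, while $r_2\nmid u_2(n)$. Hence $t_{10}=\Theta(i+1,j)$ if $i+1<k$. Similarly $t_{01}=\Theta(i,j+1)$ if $j+1<k$. So $\cW$ tiles a $k\times k$ square for every $k$, and by compactness it tiles the plane.

Finally, suppose $\sigma_0$ has a period $P\ge1$, and let $i=\ord_rP$. For $m=r^{i+1}$ and $m=2r^{i+1}$, the values of $\dig_rm$ differ but those of $\dig_r(m+P)$ agree. This contradicts \eqref{adic} with $k=i+2$.
\end{proof}

\section{Encoding the puzzle by orthogonality}
\label{sec5}

\subsection{}
We use the terminology of Section~\ref{secstack}. The goal of this section is the following.

\begin{thm}
\label{encode}
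Given $\cW$, one can effectively construct an integer $M$, a subgroup $O\subset\Z_M$ whose order $L$ is not divisible by $3$, finitely many tests, and a finite set $T$ of rational points of $G$, such that:
\begin{enumerate}
\item[(i)] $O^\perp$ and all the tests tile $G$ along $T$;
\item[(ii)] if $\cW$ tiles the plane, then some transversal passes all the tests;
\item[(iii)] if a transversal passes all the tests, then $\cW$ tiles the plane, and the transversal is not invariant under a subgroup of finite index.
\end{enumerate}
\end{thm}

A transversal will be the graph of a function $f(x,y)$, where $x\in\Z^2$ and $y$ ranges over a finite group. Each letter of the puzzle will correspond to a coordinate of $f$, and will count as present at $x$ when that coordinate depends on $y$. Two families of tests carry this dependence along lines and exclude illegal words. Two further families force the dependence to occur.

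\subsection{Blocks of primes}
For a finite set $\Pi$ of primes, let $K_\Pi$ be their product and let $\Z_\Pi=\prod_{p\in\Pi}\Z_p$. We use the pairing $\ip{a}{b}=\sum_pa_pb_p/p\in\T$, and regard an integer as an element of $\Z_\Pi$ through its residues. The map $\eps_p$ keeps the $p$-th coordinate and sets the others to zero.

A \emph{block} is a set of primes consisting of two \emph{core} primes $p,q$ and one or more \emph{clocks}. Each clock must be a sum of copies of $p$ and $q$, which is true of every prime larger than $pq$. We choose the following pairwise disjoint blocks, using only primes greater than $3$:
\begin{enumerate}
\item[(a)] two \emph{seeds}, one with core $5,7$ and clock $r_1=17$, and one with core $11,13$ and clock $r_2=37$;
\item[(b)] for each of the four core primes $q$ of the seeds, a \emph{reader} of $q$, with one clock;
\item[(c)] for each $0\le n<N$, a \emph{column}, with one clock for each letter.
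\end{enumerate}
Let $\cP$ be their union. If $q$ is a core prime of a seed, let $r(q)$ be the clock of that seed. For a block $b$, put $v_b=(1,-n)$ if $b$ is the $n$-th column, and $v_b=(1,0)$ otherwise. Put $\rho_b=r(q)$ if $b$ is the reader of $q$, and $\rho_b=1$ otherwise. Finally, let $\Pi_b$ be the core of $b$ if $b$ is a column, and the core of $b$ together with $q$ if $b$ is the reader of $q$.

For each clock $s$ of a block with core $p,q$, partition $\Z_s$ into parts of sizes $p$ and $q$, and identify each part with $\Z_p$ or $\Z_q$. A pair $(n_p,n_q)\in\Z_p\times\Z_q$ then acts on $\Z_s$, by adding $n_p$ in the parts of size $p$ and $n_q$ in the parts of size $q$. Let $\psi_s:\Z_s\to\Z_p\times\Z_q$ send the element $j$ of a part to $(j,0)$ or $(0,j)$, according as the part has size $p$ or $q$. For a core prime $q$ of a seed, let $V_q\subset\Z_{r(q)}$ be the union of the parts of size $q$.

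A block $b$ has several \emph{modes}, each of which is a map from \emph{inputs} $n\in\Z_b$ to \emph{outputs} $f\in\Z_b$. In the mode where the clock $s$ is \emph{running},
\[
f_s=(n_p,n_q)\cdot n_s,\qquad(f_p,f_q)=\psi_s(f_s),\qquad f_{s'}=n_{s'}\ \text{ for the other clocks }s'.
\]
In the \emph{idle} mode, $f_p=f_q=0$ and $f_s=n_s$ for all clocks $s$. Every mode has the following two properties.
\begin{enumerate}
\item[(B1)] The output of a clock depends only on its own input and on the core inputs. If a clock is not running, its output equals its input, and this input affects no other output.
\item[(B2)] Two different inputs with the same clock outputs have the same core outputs and different core inputs.
\end{enumerate}

A legal word $w$ sets the modes of all the blocks. The $n$-th column runs the clock of the $n$-th letter of $w$. The seeds always run. The reader of $q$ is idle if the slope of $w$ modulo $r(q)$ lies in $V_q$, and otherwise it runs. This defines a map $\Phi_w:\Z_\cP\to\Z_\cP$. An input $n\in\Z_\cP$ is \emph{adapted} to $w$ if $n_{r_1},n_{r_2}$ are the slopes of $w$.
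\begin{enumerate}
\item[(B3)] Let $b$ be a column or a reader, and let $n$ be adapted to $w$. Then there is $p\in\Pi_b$ such that adding any $k\in\Z_{\Pi_b}$ to $n$ adds $\eps_pk$ to the $\Pi_b$-part of $\Phi_w(n)$.
\end{enumerate}
Indeed, if $b$ runs the clock $s$, then $p$ is the size of the part containing $n_s$. For a running reader of $q$ we use here that $n_{r(q)}\notin V_q$, so that the output $f_q$ stays zero. If $b$ is an idle reader of $q$, then $n_{r(q)}\in V_q$ and $p=q$.

We call the following lists of clocks \emph{forbidden}. For each illegal word, the list of its $N$ clocks is forbidden. For each core prime $q$ of a seed and each legal word whose slope modulo $r(q)$ lies in $V_q$, the list of its $N$ clocks together with the clock of the reader of $q$ is forbidden. Directly from the definitions:
\begin{enumerate}
\item[(B4)] If the modes are set by a legal word, then every forbidden list contains a clock which is not running.
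\end{enumerate}

\subsection{The group}
Let $\cP'$ be the set of core primes of the columns and the readers. Put $m_p=p^2$ for $p\in\cP'$, and $m_p=p$ for the other $p\in\cP$. Let $M=\prod m_p$, and identify $\Z_M$ with $\prod\Z_{m_p}$. For $c\in\Z_M$ and $p\in\cP'$, write
\[
c_p=y_p+pf_p,\qquad0\le y_p<p,\quad f_p\in\Z_p.
\]
For $p\notin\cP'$ put $y_p=0$ and $f_p=c_p$. Let $O=\{c:y=0\}$. The coordinates $f_p$ identify $O$ with $\Z_\cP$, so $L=K_\cP$ is not divisible by $3$. The quotient $X=\Gamma/O$ is $\Z^2\times\Z_{\cP'}$, with coordinates $(x,y)$, and its dual is $O^\perp$.

A transversal is now the same thing as a function $f:X\to\Z_\cP$. Let $\phi_p\in G$ be the character $c_p/m_p$. If two points of $\Gamma$ have the same $y_p$, then $\phi_p$ vanishes on their difference exactly when they have the same $f_p$.

\subsection{Twist tests}
Let $H_1,\dots,H_k$ be subgroups of $X$ whose sum is direct, let $B_i$ be a subset of the dual of $H_i$, and let $p_1,\dots,p_k\in\cP$ be distinct. Put
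\begin{equation}
\label{twist}
E=\Big\{\chi+\sum_i\1_{B_i}(\chi|_{H_i})\,\phi_{p_i}:\chi\in O^\perp\Big\}.
\end{equation}
This set is obtained by moving pieces of $O^\perp$ to different cosets, so its measure is $1/L$. The restrictions $\chi|_{H_i}$ are independent and uniformly distributed. Hence $\ft\1_E(\gamma)=0$ unless the image of $\gamma$ in $X$ is $h_1+\dots+h_k$ with $h_i\in H_i$, and in that case
\begin{equation}
\label{twistft}
\ft\1_E(\gamma)=\frac1L\prod_i\Big(\1_{\{0\}}(h_i)+\big(e(-\phi_{p_i}(\gamma))-1\big)\,\ft\1_{B_i}(h_i)\Big).
\end{equation}
We use two families of such sets.

\emph{Invariance tests.} To each prime $p\ne r_1,r_2$, lying in a block $b$, we attach a subgroup $X_p$ of $X$. If $p$ is a core prime, $X_p$ is generated by $(K_b\rho_bv_b,0)$. If $p$ is a clock,
\[
X_p=\{(kv_b,y):\ p\rho_b\mid k,\ \text{ and }k+y_q\equiv0\ (\mathrm{mod}\ q)\text{ for both core primes $q$ of $b$}\}.
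\]
Choose finitely many nonzero generators $h$ of $X_p$. For each of them take the test \eqref{twist} with $k=1$, $p_1=p$, $H_1=\Z h$ and $B_1=\{\chi:\chi(h)\in[0,\frac12)\}$. We have $\ft\1_{B_1}(h)\ne0$, since the integrand takes its values in a half-open semicircle. Also $y_p=0$ on $X_p$. So by \eqref{twistft}, $f$ passes these tests if and only if $f_p$ is invariant under $X_p$.

Suppose that $f$ passes all the invariance tests. Let $s$ be a clock of a column or a reader $b$. Then $f_s(x,y)$ depends on $y$ only through its component in the subgroup $Y_b\subset\Z_{\cP'}$ belonging to the core of $b$. We say that $s$ is \emph{active} at $x\in\Z^2$ if $f_s(x,\cdot)$ is not constant.

\emph{Exclusion tests.} Let $p_1,\dots,p_k$ be a forbidden list, lying in the blocks $b_1,\dots,b_k$, with indices taken modulo $k$. Take the test \eqref{twist} with $H_i=Y_{b_{i-1}}$ and $B_i=\{0\}$. We claim that $f$ passes it if and only if there is no $x$ at which all the $p_i$ are active.

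If all are active at $x$, there are two points $(x,y)$, $(x,y')$, differing exactly in the components $Y_{b_1},\dots,Y_{b_k}$, at which each $f_{p_i}$ takes different values. Then no factor in \eqref{twistft} vanishes. For the converse, we need only consider distinct points $(x,y)$, $(x,y')$ that agree outside these components. The $i$-th factor vanishes if they differ in $Y_{b_{i-1}}$ and have the same $f_{p_i}$. If they agree in some $Y_{b_j}$, choose $i$ so that they differ in $Y_{b_{i-1}}$ and agree in $Y_{b_i}$. Otherwise choose $i$ so that $p_i$ is not active at $x$. This proves the claim.

\subsection{Line tests}
Let $b$ be a block, let $\Pi\subset\cP$ and $K=K_\Pi$, and let $S\subset\Z_\Pi\times\Z_\Pi$ have $K$ elements. Choose a positive integer $\kappa$ with $\kappa\equiv1\pmod K$ and $\kappa\equiv0\pmod{L/K}$, and put $v=\kappa v_b$. A step by $v$ adds one to the residues of $x_1$ modulo the primes in $\Pi$, and preserves its residues modulo the other primes in $\cP$. Put
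\begin{equation}
\label{line}
E=\bigcup_{(\eta,\om)\in S}\Big\{\chi\in G:\ \chi(v,0)\in\ip\eta1+[0,\tfrac1K),\ \ \chi|_O=\ip\om\cdot\Big\},
\end{equation}
where $\om$ is extended by zero outside $\Pi$. The union is disjoint and has measure $1/L$.

The function $\ft\1_E$ is supported on $\Z v\times O$. At the point $(kv,f)$ it equals $L^{-1}\ft\1_{[0,1/K)}(k)$ times the complex conjugate of
\[
S^*(k,f_\Pi)=\sum_{(\eta,\om)\in S}e\big(\ip\eta k+\ip\om{f_\Pi}\big).
\]
So a transversal $f$ passes this test if and only if
\begin{equation}
\label{lineft}
S^*\big(k,\,f_\Pi(x+kv,y)-f_\Pi(x,y)\big)=0\quad\text{for all }(x,y)\in X\text{ and }k\in\Z\setminus K\Z.
\end{equation}
Again we use two families.

\emph{Clock tests.} For each block $b$, with core $p,q$, take $\Pi=b$ and the following set $S$. The core part of $\eta$ and the clock part of $\om$ are arbitrary. The clock part of $\eta$ is zero. The core part of $\om$ is $(1,1)$ if $\eta=0$, and $(0,0)$ otherwise. Then $S^*(k,f)=0$ if the clock part of $f$ is nonzero. If it is zero, then $S^*(k,f)$ is a positive multiple of
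\[
pq\,\1_{pq\Z}(k)-1+e(f_p/p+f_q/q).
\]
Thus \eqref{lineft} says: \emph{if $K_b\nmid k$ and the clock outputs of $b$ agree at $(x,y)$ and $(x+kv,y)$, then its core outputs agree as well, and $pq\nmid k$.}

\emph{Core tests.} For each column or reader $b$ take $\Pi=\Pi_b$. Consider the multiset in $\Z_\Pi$ in which $\eta$ has multiplicity
\[
1+\prod_{p\in\Pi}\big(\1_{\{0\}}(\eta_p)-\1_{\{1\}}(\eta_p)\big).
\]
It has exactly $p$ elements on each line parallel to the $p$-th axis. Give these elements values $\om_p$ such that $\eta_p+\om_p$ runs through $\Z_p$. Doing this for all $p\in\Pi$ and all lines produces a set $S$ of $K$ pairs $(\eta,\om)$, and
\begin{equation}
\label{bij}
(\eta,\om)\mapsto\eta+\eps_p\om\quad\text{is a bijection $S\to\Z_\Pi$, for each }p\in\Pi.
\end{equation}
In particular, $S^*(k,\eps_pk)=0$ for all $k\ne0$ in $\Z_\Pi$.

The set $S$ has two elements with $\eta=0$. The difference $\delta$ of their $\om$-parts has no zero coordinate, by \eqref{bij}. Suppose $f$ passes the test, and fix $x$. The square matrix with entries $e(\ip\eta k+\ip\om{f_\Pi(x+kv,0)})$, with rows indexed by $0\le k<K$ and columns by $S$, has orthogonal rows of equal norm. So its columns are orthogonal too. The two columns with $\eta=0$ give
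\begin{equation}
\label{vanish}
\sum_{k=0}^{K-1}e\big(\ip\delta{f_\Pi(x+kv,0)}\big)=0.
\end{equation}

This completes the list of tests. In each slice of $G$, all of them are described by conditions of the form ``an integer linear form lies in a rational arc''. So their slices are finite unions of rational polygons, which can be computed. We now prove the three parts of Theorem~\ref{encode}.

\subsection{The common tiling}
Using Theorem~\ref{puzzle}(i), fix one legal word for each pair of slopes. For $\om\in\Z_\cP$, let $w$ be the fixed word with slopes $\om_{r_1},\om_{r_2}$, and put $\eta(\om)=-\Phi_w(\om)$. Note that $\om$ is adapted to $w$. Taking $0\le\om_p<p$, define $\tau_\om\in G$ by
\[
\tau_\om(x,c)=\sum_{p\in\cP}\Big(\frac{\om_pc_p}{m_p}+\frac{\eta_p(\om)\,(x_1+y_p)}p\Big),
\]
and let $T=\{\tau_\om:\om\in\Z_\cP\}$. No compatibility between the fixed words is required. This is why the tiling exists even when the puzzle has no nondegenerate solution.

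\begin{proof}[Proof of Theorem~\ref{encode}(i)]
The restriction of $\tau_\om$ to $O$ is $\ip\om\cdot$. So $T$ has $L$ elements, and $O^\perp$ tiles along $T$. Every test $E$ has measure $1/L$, so it suffices to show that its translates are disjoint. Suppose $E+\tau_\om$ meets $E+\tau_{\om'}$, and put $\Delta\om=\om-\om'$ and $\Delta\eta=\eta(\om)-\eta(\om')$. We must show that $\Delta\om=0$.

Let $E$ be a line test. Restriction to $O$ shows that $\Delta\om$ vanishes outside $\Pi$. By the choice of $\kappa$ we have $\tau_\om(v,0)=\ip{\eta_\Pi(\om)}1$. It follows from \eqref{line} that
\[
(\Delta\eta_\Pi,\Delta\om_\Pi)\in S-S.
\]
For a core test, $\Pi$ contains neither $r_1$ nor $r_2$, so $\om,\om'$ use the same word. By (B3), $\Delta\eta_\Pi+\eps_p\Delta\om_\Pi=0$ for some $p\in\Pi$, and \eqref{bij} gives $\Delta\om=0$.

For the clock test of a block $b$, the mode of $b$ is the same for $\om$ and $\om'$, since either $b$ is a seed or the two words agree. By the form of $S$, the clock part of $\Delta\eta_b$ is zero. By (B2), so is its core part. By the form of $S$ again, the core part of $\Delta\om_b$ is zero. Now (B2) gives $\Delta\om=0$.

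Let $E$ be a twist test, so that for some $\chi,\chi'\in O^\perp$,
\begin{equation}
\label{meet}
\chi+\sum_i\1_{B_i}(\chi|_{H_i})\phi_{p_i}+\tau_\om=\chi'+\sum_i\1_{B_i}(\chi'|_{H_i})\phi_{p_i}+\tau_{\om'}.
\end{equation}
Restriction to $O$ shows that $\Delta\om$ vanishes outside $\{p_1,\dots,p_k\}$, so $\om,\om'$ use the same word. It also shows that $\Delta\om_{p_i}=0$ if $\chi,\chi'$ agree on $H_i$. For $(x,y)\in H_i$, evaluate \eqref{meet} at the point of $\Gamma$ over $(x,y)$ with $f=0$. All the $\phi_{p_j}$ vanish there, and we get
\begin{equation}
\label{diff}
(\chi'-\chi)(x,y)=\sum_{p\in\cP}\frac{\Delta\eta_p\,(x_1+y_p)}p.
\end{equation}

Consider an invariance test for a prime $p$ in a block $b$. Then $\Delta\eta$ vanishes outside $b$. If $p$ is a clock, it vanishes outside $p$ and the core of $b$, by (B1). In both cases \eqref{diff} is zero on $X_p$, so $\Delta\om=0$.

For an exclusion test, \eqref{diff} is zero on $H_i$ if $\Delta\eta$ vanishes on the core of $b_{i-1}$. This holds if $\Delta\om_{p_{i-1}}=0$. By (B1), it also holds if $p_{i-1}$ is not running. By (B4), some clock in the list is not running. Starting from it and going around the cycle, we obtain $\Delta\om_{p_i}=0$ for all $i$.
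\end{proof}

\subsection{From a solution to a transversal}

\begin{proof}[Proof of Theorem~\ref{encode}(ii)]
Take the solution from Theorem~\ref{puzzle}(ii), and put
\[
f(x,y)=\Phi_{w(x)}(n),\qquad\text{where }n_p=x_1+y_p\bmod p.
\]
The input $n$ is adapted to $w(x)$. Along a line $x+\Z v_b$, the mode of the block $b$ depends only on $x_1$ modulo $\rho_b$. Together with (B1), this shows that $f$ passes the invariance tests. A clock which is not running at $x$ is not active there. So by (B4), $f$ passes the exclusion tests.

In a line test, a step by $kv$ adds $k$ to the inputs in $\Pi$. It changes neither the other inputs nor the modes of the blocks that meet $\Pi$. The clock tests are therefore passed by (B2). In a core test, (B3) shows that the difference in \eqref{lineft} equals $\eps_pk$ for some $p\in\Pi$, and we have $S^*(k,\eps_pk)=0$.
\end{proof}

\subsection{From a transversal to a solution}

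\begin{proof}[Proof of Theorem~\ref{encode}(iii)]
Let $f$ pass all the tests. Let $s$ be a clock of a column or a reader $b$, and let $s\rho_b\mid k$. By invariance under $X_s$, the function $f_s(x+kv_b,\cdot)$ is a translate of $f_s(x,\cdot)$. So $s$ is active at both points or at neither. In the second case, $f_s$ has the same constant value over both points.

\emph{Claim.} Suppose no clock of $b$ is active at $x$. If $k$ is divisible by $\rho_b$ and by all the clocks of $b$, then the core outputs of $b$ agree at $(x,0)$ and $(x+kv_b,0)$.

Let $\kappa$ be the multiplier in the clock test of $b$. The core outputs have period $K_b\rho_b$ along $v_b$, and $k\kappa\equiv k$ modulo this period. So we may replace $k$ by $k\kappa$, and may assume that $K_b\nmid k$. The clock outputs agree at the two points by the first paragraph, and the clock test proves the claim.

The claim applies to all the points in the sum \eqref{vanish}, because the multiplier of the core test is divisible by every prime of $\cP$ outside $\Pi_b$.

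Suppose first that $b$ is a column. If no clock of $b$ were active at $x$, all the terms of \eqref{vanish} would be equal, which is impossible. So at every point some clock of $b$ is active. Along a line $x+\Z v_b$, the activity of a clock $s$ depends only on $x_1$ modulo $s$. By the Chinese remainder theorem, some clock must be active at all points of the line. We write on the line the letter of the smallest such clock.

This defines maps $\sigma_0,\dots,\sigma_{N-1}$. All the clocks of the word $w(x)$ are active at $x$, so this word is legal by the exclusion tests. We have thus obtained a solution.

Next, let $p,q$ be the core primes of a seed, in either order, and let $r$ be its clock. We show that the clock of the reader of $q$ is active somewhere. By the invariance tests, $F(j)=f_q((j,0),0)$ has period $pqr$. If the reader were nowhere active, then the claim and \eqref{vanish} would show that $e(\delta_qF(j)/q)$ sums to zero over each coset of the subgroup of order $q$ in $\Z_{pqr}$. Consequently,
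\begin{equation}
\label{seed}
\sum_{j\in\Z_{pqr}}e(\delta_qF(j)/q)=0.
\end{equation}
Now apply the clock test of the seed to the points $(kv,0)$, $0\le k<pqr$. Their first coordinates run through $\Z_{pqr}$. Points with the same value of $f_r$ have the same value of $F$, and different values of $k$ modulo $pq$. So each of the $r$ values of $f_r$ occurs exactly $pq$ times. Then \eqref{seed} gives a vanishing sum of $r$ roots of unity of order dividing $q$. The length of such a sum is divisible by the prime $q$, and this is a contradiction.

At a point $x$ where the reader of $q$ is active, the exclusion tests show that the slope of $w(x)$ modulo $r$ is not in $V_q$. In the same way, at some point this slope is not in $V_p$. Since $V_p\cup V_q=\Z_r$, the slope is not constant. This holds for both seeds, so the solution is nondegenerate. By Theorem~\ref{puzzle}(iii), $\cW$ tiles the plane.

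If the transversal were invariant under a subgroup of finite index, then $f$ would be invariant under $P\Z^2$ for some $P\ge1$. Then $\sigma_0$ would be periodic, contrary to Theorem~\ref{puzzle}(iii).
\end{proof}

\section{Proof of the main theorem}
\label{sec6}

\subsection{The polytope that tiles}
Apply Theorem~\ref{stack} to the tests of Theorem~\ref{encode}, and let $W$ be the resulting polytope. Apply Theorem~\ref{cav} to $W$, with $\cL=\Z^3$ and the $512$ vectors of $\{1,\dots,8\}^3$. This gives a polytope $\Om$ of volume $1/L$. Choosing representatives of $T$ in $\mathbb Q^3$, we see that $\Om$ tiles along $T+\Z^3$. After a translation of $T$ we may assume that $0\in T$.

By Theorem~\ref{cav}, $\Om$ is spectral if and only if $W$ has a spectrum in $\Z^3$. By Theorem~\ref{stack}, this holds if and only if some transversal passes all the tests. By Theorem~\ref{encode}, this holds if and only if $\cW$ tiles the plane.

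Suppose a spectrum of $\Om$ is invariant under a lattice of rank three. Every limit of its translates is again a translate, so we may assume that it lies in $\Z^3$. By Theorem~\ref{stack}(ii), it comes from a transversal which passes all the tests and is invariant under a subgroup of finite index. This contradicts Theorem~\ref{encode}(iii). All the assertions of Theorem~\ref{main} about $\Om$ are now proved.

\subsection{The polytope that does not tile}
Kolountzakis and Matolcsi \cite{KM06b} found a spectral set of six points in $\Z_8^3$. That is, there are sets $A,B\subset\Z^3$ of six points each, with $0\in A$, such that the matrix $(e(a\cdot b/8))_{a\in A,\,b\in B}$ has orthogonal columns. The six translates $\Om+a$ are disjoint. Let $P$ be the rational polytope which coincides with their union up to measure zero. Its translates along $8\Z^3$ are disjoint. Apply Theorem~\ref{cav} to $P$, with $\cL=8\Z^3$ and any basis of $\cL$, and call the result $\Om'$.

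A tiling by $\Om'$ would be $8\Z^3$-periodic, with $512/|\Om'|=512L/6$ tiles per period. This is not an integer, since $3\nmid L$. So $\Om'$ does not tile.

The function $h(k)=\frac1{36}\big|\sum_{b\in B}e(b\cdot k/8)\big|^2$ satisfies $h(0)=1$ and $\sum_{a\in A}h(k-a)=1$. Hence the positive measure $\sum_{t\in T}\sum_{k\in\Z^3}h(k)\delta_{t+k}$ has a unit atom at the origin, and its convolution with $\1_P$ is $1$ a.e. As this measure is $8\Z^3$-periodic, the same is true with $\Om'$ in place of $P$. So $\Om'$ weakly tiles its complement.

It remains to show that $\Om'$ is spectral if and only if $\Om$ is. If $\Om$ is spectral, it has a spectrum $\Lam\subset\Z^3$. Since
\begin{equation}
\label{prod}
\ft\1_P(\xi)=\ft\1_\Om(\xi)\sum_{a\in A}e(-a\cdot\xi),
\end{equation}
the set $\Lam+B/8$ is orthogonal for $P$. If $g\in L^2(P)$ is orthogonal to the corresponding exponentials, then $\sum_ag(x+a)e(-a\cdot b/8)=0$ a.e.\ on $\Om$ for each $b\in B$, and so $g=0$. Thus $\Lam+B/8$ is a spectrum of $P$. It lies in $\frac18\Z^3$, so it is also a spectrum of $\Om'$.

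Conversely, suppose $\Om'$ is spectral. By Theorem~\ref{cav}, $P$ has a spectrum $\Lam\subset\frac18\Z^3$. Let $\mu$ be the measure associated with $P$ and $\Lam$ in Section~\ref{secmu}. It is $8\Z^3$-periodic, and $\delta_A\ast\mu-\delta_0$ is a weak tiling measure for $\Om$. By Theorem~\ref{cav}(i),
\[
\sum_{a\in A}\mu(\{-t-a\})=1,\qquad t\in\{1,\dots,8\}^3.
\]
Summing over $t$, we find that $\mu$ gives total mass $512/6$ to the integer points of the torus $\R^3/8\Z^3$. On the other hand, the definition of $\mu$ gives, for $k\in\Z^3$,
\[
\int_{\R^3/8\Z^3}e(-k\cdot x)\,d\mu(x)=\frac{512}{6|\Om|}\,\gamma(k),\qquad\gamma(k)=\lim_R\frac{\#\{\lam\in\Lam_R:\lam+k\in\Lam\}}{\#\Lam_R}.
\]
Average over $k\in Q_n$ and let $n\to\infty$. By dominated convergence, the left hand side tends to the mass of the integer points. Hence the average of $\gamma$ over $Q_n$ tends to $|\Om|$. So there are $\lam_n\in\Lam$ such that the set $(\Lam-\lam_n)\cap Q_n$ has at least $(|\Om|-o(1))\,\#Q_n$ elements. By \eqref{prod} we have $\ft\1_P=6\,\ft\1_\Om$ on $\Z^3$, so these sets are orthogonal for $\Om$. Theorem~\ref{dens} now shows that $\Om$ is spectral. This completes the proof of Theorem~\ref{main}. \qed

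\section{Open problems}
\label{sec7}

\subsection{}
Our polytopes have many components. Is spectrality undecidable for connected rational polytopes in $\R^3$? For connected domains, spectrality is tied to the existence of commuting self-adjoint extensions of the partial derivatives, which was the starting point of \cite{Fug74}.

\subsection{}
Is it decidable whether a rational polytope weakly tiles its complement? Theorem~\ref{main} gives no information here, because all the polytopes it produces do so.

\subsection{}
The spectra constructed above are periodic in one direction. Is there a spectral rational polytope none of whose spectra has a nonzero period?

\end{document}
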